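\documentclass{article}

\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\real}{\mathbb{R}}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\naturals}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\width}{\omega}
\newcommand{\lengths}{\mathcal{L}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Index}{index}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Per}{Per}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{\texttt{Claim}}
\makeatletter
\@addtoreset{claim}{theorem}
\makeatother
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

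\begin{document}

\title{Widths of surfaces with boundary and multiplicity of periodic billiard trajectories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that every $p$-width of a compact surface with smooth boundary is a sum of lengths of closed billiard trajectories, with at most $p$ reflections in total. This proves the billiard conjecture stated by O. Chodosh and S. Cholsaipant. No convexity is assumed. By a Lusternik-Schnirelmann argument we then find two geometrically distinct periodic billiard trajectories in every smooth bounded planar domain. A generic domain has infinitely many, and their reflection points are dense in the boundary.
\end{abstract}

\section{Introduction}

The method of L. Lusternik and L. Schnirelmann \cite{ls} rests on an alternative: two consecutive min-max values are either different, or the critical set at their common level is large.
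F.C. Marques and A. Neves \cite{marques-neves} and N.S. Aiex \cite{aiex} applied it to the widths $\{\width_p\}_{p\in\naturals}$ of a closed manifold.
In their arguments a small critical set forces the widths to increase, and a short list of areas forces them to increase linearly.
This is impossible, because the widths grow sublinearly.

Our aim is to carry this argument over to billiards.
A smooth strictly convex planar domain has infinitely many periodic billiard trajectories by the work of G.D. Birkhoff \cite{birkhoff}.
Without convexity the critical inscribed polygons may leave the domain, and there need not even be a chord orthogonal to the boundary at both ends \cite{bos}.
V. Benci and F. Giannoni \cite{benci-giannoni} proved that one periodic trajectory always exists (see also \cite{albers-mazzucchelli}).
We know of no earlier result that gives a second one in an arbitrary smooth domain.

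What is missing in order to run the argument is a description of the critical set.
On a closed surface, O. Chodosh and C. Mantoulidis \cite{chodosh-mantoulidis} proved that each width is a sum of lengths of closed geodesics, and they asked for the analogue on surfaces with boundary.
The expected answer is stated by Chodosh and S. Cholsaipant \cite[Conjecture 1]{chodosh-cholsaipant} as the \emph{billiard conjecture}: each width of a smooth bounded planar domain is a sum of lengths of billiard trajectories that either close up or meet the boundary orthogonally at both ends.
For convex domains and $p=1$ it follows from work of S. Donato and R. Montezuma \cite{donato-montezuma}.
A version for convex polygons, and for piecewise geodesic boundaries, is proved in \cite{chodosh-cholsaipant} by reflecting solutions of the Allen-Cahn equation across the boundary.
All widths are now known for the hemisphere \cite{marx-kuo} and for finite quotients of flat tori \cite{sun}, where the boundary is again piecewise geodesic.

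We prove the conjecture for every compact Riemannian surface with smooth boundary, and we bound the number of reflections by $p$ (Theorem \ref{billiard theorem}).
We then show that if $\width_p=\width_{p+1}$, every interior point lies on a periodic trajectory (Theorem \ref{equal widths}).
The counting argument now gives two geometrically distinct periodic trajectories on every such surface (Theorem \ref{two orbits}).
For a $C^\infty$-generic planar domain we obtain infinitely many (Theorem \ref{generic}).
We do not prove that \emph{every} smooth domain has infinitely many.

The proof of the conjecture needs no boundary regularity theory.
We close each boundary component by a cap whose points are all very close to its tip.
This hardly changes the widths, so the theorem of Chodosh-Mantoulidis and the index bound of J. Marx-Kuo, L. Sarnataro and D. Stryker \cite{mkss1} apply.
A geodesic that enters a cap obliquely is reflected.
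One that enters orthogonally may come out anywhere, again orthogonally, and this produces the free ends.

Several ideas are borrowed.
Counting reflections by the Morse index of approximating smooth orbits is due to Benci and Giannoni, who used a potential where we use a cap.
The counting in Theorem \ref{two orbits} is that of \cite{marques-neves,aiex}, and D. Cristofaro-Gardiner and M. Hutchings \cite{cg-hutchings} used it to find two orbits of a smooth three-dimensional Reeb flow.
Theorem \ref{generic} follows the perturbation scheme of K. Irie \cite{irie} and Irie-Marques-Neves \cite{imn}, together with a transversality argument of the kind used by V. Petkov and L. Stoyanov \cite{petkov-stoyanov}.

Section 2 fixes the definitions and states the results we quote.
Section 3 constructs the caps, proves the billiard conjecture and treats the case of equal widths.
Section 4 contains the consequences for periodic trajectories.

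\section{Preliminaries}

In the whole paper $(\Sigma,g)$ is a compact connected smooth Riemannian surface with non-empty smooth boundary.
A \emph{planar domain} is such a surface contained in $\real^2$, with the Euclidean metric.

\medskip
\noindent\textbf{Sweepouts and Widths}

Let $(S,g)$ be a compact connected surface, with or without boundary.
Write $\mathcal{C}(S)$ for the space of sets of finite perimeter with the $L^1$ distance, and $\Per_g(E)$ for the perimeter of $E$ in the interior of $S$.
The quotient $\mathcal{Z}(S)$ of $\mathcal{C}(S)$ by $E\mapsto S\setminus E$ is the space of null-homologous relative $1$-cycles mod $2$, and $\Per_g$ descends to the mass.
Let $\bar\lambda\in H^1(\mathcal{Z}(S);\integer_2)$ be the class of the double cover $\mathcal{C}(S)\to\mathcal{Z}(S)$.

\begin{definition}
A $p$-\emph{sweepout} is a continuous map $\Phi:X\to\mathcal{Z}(S)$, defined on a finite cubical complex, such that $\Phi^*\bar\lambda^p\neq0$.
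We also require that it has no concentration of mass: the perimeter of $\Phi(x)$ in a ball of radius $\rho$ tends to $0$ with $\rho$, uniformly in $x$ and in the ball.
The $p$-\emph{width} is
\[
\width_p(S,g)=\inf_\Phi\,\sup_{x\in X}\Per_g(\Phi(x)),
\]
where the infimum is over all $p$-sweepouts.
\end{definition}

If $g\leq C^2g'$ then $\width_p(S,g)\leq C\width_p(S,g')$.
Hence $\width_p$ is continuous in the metric, and locally Lipschitz along smooth families of metrics.

\begin{theorem}[Weyl law \cite{lmn}, with the constant of \cite{chodosh-mantoulidis}]\label{weyl}
For every compact connected surface $(S,g)$, with or without boundary,
\[
\lim_{p\to\infty}p^{-1/2}\,\width_p(S,g)=\sqrt{\pi\area(S,g)}.
\]
\end{theorem}

The index of a closed geodesic is the index of the second variation of length on normal vector fields along it.

\begin{theorem}[\cite{chodosh-mantoulidis,mkss1}, see also {\cite[Theorem 1.2]{mkss2}}]\label{closed case}
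Let $(M,g)$ be a closed Riemannian surface and $p\in\naturals$.
There are closed geodesics $\sigma_1,\ldots,\sigma_N$ and positive integers $m_1,\ldots,m_N$ such that
\[
\width_p(M,g)=\sum_{j=1}^N m_j\length(\sigma_j),\qquad \sum_{j=1}^N\Index(\sigma_j)\leq p.
\]
\end{theorem}

The topological input is the Vanishing Lemma (see \cite[\S2]{aiex}).
It says that if a complex $X$ is the union of subcomplexes $Y$ and $Z$, and $\lambda\in H^1(X;\integer_2)$ satisfies $\lambda^{p+1}\neq0$ and $\lambda|_Z=0$, then $\lambda^p|_Y\neq0$.
We use it in the following form.

\begin{lemma}\label{ls inequality}
Let $B$ be a smooth closed disc in the interior of $\Sigma$, and let $\beta\geq0$ be a smooth function with $\beta\geq1$ on $B$.
There is $\delta>0$ such that, for all $p\in\naturals$ and $\tau\geq0$,
\[
\width_{p+1}\big(\Sigma,(1+\tau\beta)^2g\big)\geq\width_p(\Sigma,g)+\delta\tau.
\]
\end{lemma}

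\begin{proof}
The function $h(E)=|\area(E\cap B)/\area(B)-1/2|$ is continuous on $\mathcal{Z}(\Sigma)$.
By the relative isoperimetric inequality there is $\delta>0$ such that $E$ has perimeter at least $\delta$ in $B$ whenever $h(E)\leq1/4$.

Let $\Phi:X\to\mathcal{Z}(\Sigma)$ be a $(p+1)$-sweepout.
Subdivide $X$ so that $h\circ\Phi$ oscillates by less than $1/8$ on each closed cell.
Let $Y$ be the union of the closed cells on which $h\circ\Phi$ takes a value at most $1/8$, and let $Z$ be the union of the other closed cells.
Over $Z$ the double cover has a section, given by the set that fills more than half of $B$.
Thus $\Phi^*\bar\lambda$ vanishes on $Z$, and $\Phi|_Y$ is a $p$-sweepout.
For $x\in Y$ we have $h(\Phi(x))\leq1/4$, so the perimeter of $\Phi(x)$ in the metric $(1+\tau\beta)^2g$ is at least $\Per_g(\Phi(x))+\delta\tau$.
Taking the supremum over $Y$ proves the lemma.
\end{proof}

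\medskip
\noindent\textbf{Billiard Trajectories}

\begin{definition}
A \emph{billiard path} is a continuous unit speed curve in $\Sigma$ that solves the geodesic equation outside a locally finite set of times, called \emph{reflections}.
At a reflection the curve meets $\partial\Sigma$ transversally, the tangential part of its velocity is continuous and the normal part changes sign.

A \emph{periodic trajectory} is a billiard path $\real/\ell\integer\to\Sigma$.
An \emph{orthogonal arc} is a billiard path $[0,\ell]\to\Sigma$ that meets $\partial\Sigma$ orthogonally at both ends; the ends are not counted as reflections.
Both are called \emph{closed trajectories} of length $\ell$.

A \emph{billiard cycle} is a finite sum $\sum m_j\gamma_j$ of closed trajectories with positive integer coefficients.
Its length is $\sum m_j\length(\gamma_j)$.
Its number of reflections is the total number of reflections of the $\gamma_j$, without the weights $m_j$.
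\end{definition}

A billiard path may touch $\partial\Sigma$ tangentially, but it is not allowed to bend along it.
In a planar domain a closed trajectory is therefore a finite polygonal line, as in \cite{chodosh-cholsaipant}.
An orthogonal arc of length $\ell$, run forth and back, is a periodic trajectory of length $2\ell$.

Two periodic trajectories are \emph{geometrically distinct} if their images differ.
A billiard path is determined by its velocity at one time.
Two periodic trajectories with the same image share a geodesic segment, so they agree up to iteration, time shift and reversal.
In particular they have the same minimal period.

Fix a surface $S$ without boundary that contains $\Sigma$ isometrically.
We take $S=\real^2$ for planar domains and a closed surface otherwise.
Define \emph{formal cycles} like billiard cycles, except that the geodesic pieces are geodesics of $S$ and may leave $\Sigma$.
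Let $\lengths(\Sigma,g)$ be the set of lengths of formal cycles.

\begin{lemma}\label{sard}
The set $\lengths(\Sigma,g)$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Given a formal cycle, list each trajectory as many times as its coefficient.
Mark the reflections, the ends, and enough further points that the pieces between consecutive marks are shorter than the injectivity radius of $S$.
Let the reflections and ends vary in $\partial\Sigma$, and the other marks in $S$.
The sum of the distances between consecutive marks is smooth on the open set where these distances are positive and less than the injectivity radius.
By the first variation formula the given cycle is a critical point.
Only countably many functions arise in this way, so the result follows from Sard's theorem.
\end{proof}

\section{The Critical Set of a Surface with Boundary}

We approximate $\Sigma$ by closed surfaces with almost the same widths, and study the limits of their closed geodesics.
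The double of $\Sigma$ is the first closed surface that comes to mind, but it does not serve.
Its widths are not those of $\Sigma$, and its geodesics can bend along concave parts of $\partial\Sigma$.

Choose a small $a>0$.
On the collar of points at distance at most $a$ from $\partial\Sigma$ we use coordinates $(r,s)\in[-a,0]\times\partial\Sigma$, where $-r$ is the distance to the boundary and $s$ is arclength on it.
Then
\[
g=dr^2+J(r,s)^2ds^2,\qquad J(0,s)=1.
\]
We extend $J$ smoothly to $r>0$, and we may assume $3/4\leq J\leq2$.

Fix a smooth function $v$ that vanishes on $(-\infty,0]$, such that $v''$ is positive and non-decreasing on $(0,\infty)$ and $v(1)=1$.
It satisfies
\begin{equation}\label{v}
0\leq v\leq v'\leq v''\quad\text{on }(-\infty,1].
\end{equation}
Fix also a smooth $\chi:\real\to[0,1]$ that equals $1$ on $(-\infty,1/4]$ and $0$ on $[1/2,\infty)$.

For small $\eps>0$ define $r_\eps\in(\eps/2,\eps)$ by $1-v(r_\eps/\eps)=\eps^2$, and put
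\[
J_\eps=1+\chi(r/\eps)(J-1),\qquad f(r)=\sqrt{1-v(r/\eps)}\quad\text{for }r\leq r_\eps.
\]
Consider a component of $\partial\Sigma$, of length $b$.
We have $f(r_\eps)=\eps$, and $f'(r_\eps)\to-\infty$ as $\eps\to0$.
So we can extend $f$ smoothly over an interval $[r_\eps,R_\eps]$ in such a way that
\[
f'\leq-\frac{\pi}{b}\ \text{ on }[r_\eps,R_\eps],\qquad f(r)=\frac{2\pi}{b}(R_\eps-r)\ \text{ near }R_\eps.
\]
Note that $R_\eps-r_\eps\leq b\eps/\pi$.
We extend the metric from the collar of this component to $-a\leq r<R_\eps$ by
\[
dr^2+G^2ds^2,\qquad G=J_\eps f.
\]
Near $r=R_\eps$ this is a punctured flat disc in polar coordinates.
We add its centre, which we call the \emph{tip}.
Doing so for each boundary component gives a smooth closed Riemannian surface $M_\eps(g)$ that contains $(\Sigma,g)$.

From now on $C$ denotes positive constants independent of $\eps$.
Write
\[
\kappa=\partial_r\log J_\eps,\qquad w=-f'/f\geq0,\qquad k=\partial_r\log G=\kappa-w.
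\]

\begin{lemma}\label{estimates}
For small $\eps$ the following hold on $\{-a\leq r<R_\eps\}$:
\begin{enumerate}[(i)]
\item $|\kappa|+|\partial_s\log J_\eps|\leq C$ and $|\partial_r\kappa|\leq C(1+w)$;
\item $1-f^2\leq C\eps w$;
\item $\partial_rk+2k^2\leq C(1+w)-w/\eps$ wherever $f\geq\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\leq r_\eps$ we have $w=v'(r/\eps)/(2\eps f^2)$, and for $r\geq r_\eps$ we have $w\geq\pi/(b\eps)$.
Hence $w\geq1/(C\eps)$ whenever $r\geq\eps/4$.

Since $J-1=O(r)$, the first derivatives of $J_\eps$ are bounded and $|\partial_r^2J_\eps|\leq C/\eps$.
Moreover $J_\eps=J$ for $r\leq\eps/4$.
This gives (i).

For $r\leq r_\eps$, \eqref{v} gives $1-f^2=v(r/\eps)\leq v'(r/\eps)\leq2\eps w$.
For $r\geq r_\eps$, (ii) follows from the lower bound on $w$.

Finally, $f\geq\eps$ means $r\leq r_\eps$.
There, by \eqref{v},
\[
w'-2w^2=\frac{v''(r/\eps)}{2\eps^2f^2}\geq\frac{w}{\eps}.
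\]
As $\partial_rk+2k^2=\partial_r\kappa+2\kappa^2-4\kappa w-(w'-2w^2)$, we obtain (iii).
\end{proof}

The caps have no effect on the widths in the limit.

\begin{lemma}\label{widths converge}
For every $p\in\naturals$,
\[
\width_p(\Sigma,g)\leq\width_p(M_\eps(g))\leq(1+C\eps)\,\width_p(\Sigma,g).
\]
\end{lemma}

\begin{proof}
A continuous map between spaces of sets that commutes with taking complements pulls $\bar\lambda$ back to $\bar\lambda$.
The map $E\mapsto E\cap\Sigma$ is of this kind, and it does not increase the perimeter in any open set.
This proves the first inequality.

For the second, let $D=\{r\geq r_\eps\}$, a union of closed discs around the tips.
Fix a smooth function $\eta$ on $[-a,0]$ that equals $0$ near $-a$ and $1$ near $0$.
The formula $F_1(r,s)=(r+r_\eps\eta(r),s)$, extended by the identity, defines a diffeomorphism from $\Sigma$ onto the closure of $M_\eps(g)\setminus D$.
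Since $f\leq1$, it satisfies $|dF_1|\leq1+C\eps$.
The formula
\[
F_2(r,s)=\big(R_\eps-(R_\eps-r_\eps)(1+r/a)^2,\,s\big)
\]
defines a diffeomorphism from $A=\{-a<r\leq0\}$ onto $D$ minus the tips.
It satisfies $|dF_2|\leq C\eps$, and $|dF_2|\to0$ as $r\to-a$.

Put $\hat E=F_1(E)\cup F_2(E\cap A)$.
The map $E\mapsto\hat E$ is continuous and commutes with complements.
Because $F_1=F_2$ on $\partial\Sigma$, the two traces of $\hat E$ on $\partial D$ agree, so $\partial D$ carries no perimeter.
Neither do the tips, which are isolated points.
Therefore $\Per(\hat E)\leq(1+C\eps)\Per_g(E)$.
A family with bounded perimeter and no concentration of mass is sent to one with no concentration of mass; at the tips this follows from $|dF_2|\to0$.
The second inequality follows.
\end{proof}

We turn to geodesics.
For a unit speed geodesic $(r(t),s(t))$ in $\{r>-a\}$, put $c=G^2\dot s$ and $q=c/G$.
Away from the tips the geodesic equations read
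\begin{equation}\label{geodesic}
\dot r^2+q^2=1,\qquad \ddot r=(\kappa-w)q^2,\qquad \dot c=(\partial_s\log J_\eps)\,q^2,
\end{equation}
and they imply $\dot q=-k\dot rq$.
Near a passage through a tip the geodesic is radial, $c=0$, and $\dot r$ jumps from $1$ to $-1$.
Thus $r$ and $c$ are Lipschitz functions of $t$, uniformly in $\eps$.
Where $c\neq0$ we also have
\begin{equation}\label{speed}
G\geq|c|,\qquad |q|\geq|c|/2,\qquad 0<|\dot s|\leq1/|c|.
\end{equation}

In the next two statements $\eps_i\to0$, the metrics $g_i$ on $\Sigma$ converge smoothly to $g$ and equal $g$ on the collar, and $M_i=M_{\eps_i}(g_i)$.

\begin{lemma}\label{systole}
There is $\ell_0>0$ such that, for $i$ large, every closed geodesic of $M_i$ has length at least $\ell_0$.
\end{lemma}

\begin{proof}
A closed geodesic of length less than $a/2$ that is not contained in $\{r>-a/2\}$ stays in a fixed compact subset of the interior of $\Sigma$.
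The metrics converge smoothly there, so its length is bounded from below.

Suppose that it is contained in $\{r>-a/2\}$.
At a minimum of $r$ we have $q^2=1$ and $\ddot r\geq0$, so $w\leq C$.
Lemma \ref{estimates}(ii) then gives $|c|=G\geq2/3$ at this point, for $i$ large.
If the length is below a fixed constant, it follows that $|c|\geq1/2$ along the whole geodesic.
By \eqref{speed}, $s$ is strictly monotone and $|\dot s|\leq2$.
In order to close up, $s$ must go around a boundary component, so the length is at least half the length of that component.
\end{proof}

\begin{proposition}\label{convergence}
Let $\Gamma_i=\sum_jm_{i,j}\sigma_{i,j}$ be non-empty finite sums of closed geodesics of $M_i$, with positive integer coefficients, such that
\[
\sum_jm_{i,j}\length(\sigma_{i,j})\to L<\infty,\qquad\sum_j\Index(\sigma_{i,j})\leq p.
\]
Then $(\Sigma,g)$ has a billiard cycle $\Gamma$ of length $L$ with at most $p$ reflections.
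Moreover, along a subsequence, an interior point of $\Sigma$ lies on $\Gamma$ if and only if it is a limit of points of $\Gamma_i$.
\end{proposition}

\begin{proof}
By Lemma \ref{systole} the sums $\sum_jm_{i,j}$ are bounded.
Passing to a subsequence, we may assume that the number of terms, the coefficients and the indices do not depend on $i$, and that the lengths converge.
So it is enough to treat one sequence of closed geodesics $\sigma_i$, of index $m$ and lengths $\ell_i\to\ell>0$.
We will obtain from it closed trajectories of total length $\ell$ with at most $m$ reflections.

Regard $\sigma_i$ as an $\ell_i$-periodic unit speed curve defined on $\real$.
Let $d_i(t)$ be the $g$-distance from $\sigma_i(t)$ to $\partial\Sigma$ if $\sigma_i(t)\in\Sigma$, and $0$ otherwise.
By the Arzel\`a-Ascoli theorem and a diagonal argument we may assume the following.
\begin{enumerate}[(a)]
\item The functions $d_i$ converge locally uniformly to a function $d$. On $\{d>0\}$ the curves $\sigma_i$ converge locally smoothly to a unit speed geodesic $\gamma$.
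\item On $U=\{d<a\}$ the functions $r_i$ and $c_i$ associated with $\sigma_i$ converge locally uniformly to $r=-d$ and to a function $c$.
\item On $U\cap\{c\neq0\}$ the maps $s_i$ converge locally uniformly to a map $s$, by \eqref{speed}. There we put $\gamma=(r,s)$.
\end{enumerate}
This defines a continuous curve $\gamma$ in $\Sigma$ on the complement of the closed set
\[
Z=\{t:\ d(t)=0,\ c(t)=0\}.
\]
Let $\mu_i$ be the measure $wq^2\,dt$ along $\sigma_i$, which is zero while $\sigma_i$ is in $\Sigma$.
On a compact interval $I\subset U\cap\{c\neq0\}$, integrating the equation for $\ddot r$ gives
\begin{equation}\label{force}
\mu_i(I)\leq2+C|I|.
\end{equation}
We may therefore assume that $\mu_i$ converges weakly on $\real\setminus Z$ to a measure $\mu$, which is supported in $\{d=0\}$.
All these limits are $\ell$-periodic.

\begin{claim}\label{ends}
Every $t_0\in Z$ is an isolated zero of $d$, and on each side of $t_0$ the geodesic $\gamma$ meets $\partial\Sigma$ orthogonally.
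\end{claim}

Choose a compact interval $I\subset U$ centred at $t_0$ on which $|c_i|\leq1/4$ for $i$ large.
At a time in $I$ with $|\dot r_i|\leq1/2$ we have $q^2\geq3/4$.
Hence $G=|c_i|/|q|\leq1/3$ and $f\leq1/2$.
By Lemma \ref{estimates}(ii) and \eqref{geodesic}, $\ddot r_i\leq-1/(C\eps_i)$ at such a time.

So $\dot r_i$ can cross $[-1/2,1/2]$ only downwards, and it does so in time at most $C\eps_i$, or by a jump at a tip.
Thus $I$ splits into three consecutive intervals, some possibly empty.
On the first $\dot r_i>1/2$, the second has length at most $C\eps_i$, and on the third $\dot r_i<-1/2$.
In the limit, $r$ is strictly increasing up to some $t_*\in I$ and strictly decreasing after it.
Since $r\leq0=r(t_0)$, we get $t_*=t_0$ and $d>0$ on $I\setminus\{t_0\}$.
The tangential velocity $c/J$ of $\gamma$ tends to $0$ as $t\to t_0$, and the claim is proved.
Note that the two one-sided limits of $\gamma$ at $t_0$ may be different points of $\partial\Sigma$.

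\begin{claim}\label{equations}
On $U\cap\{c\neq0\}$ we have $\dot r^2+c^2/J^2=1$ almost everywhere and, in the sense of distributions,
\[
\dot s=\frac{c}{J^2},\qquad\dot c=(\partial_s\log J)\frac{c^2}{J^2},\qquad\ddot r=(\partial_r\log J)\frac{c^2}{J^2}-\mu.
\]
\end{claim}

Let $I$ be a compact interval in this set.
By \eqref{speed}, $G$ and $|q|$ are bounded away from zero along $\sigma_i|_I$.
So \eqref{force} bounds $\int_Iw\,dt$, and Lemma \ref{estimates}(ii) gives $\int_I(1-f^2)\,dt\to0$.
Since $1-f^2\geq v(1/4)$ where $r\geq\eps_i/4$, the set of times in $I$ with $r_i\geq\eps_i/4$ has measure tending to zero.
At all other times $J_{\eps_i}$ agrees with $J$ near $\sigma_i(t)$.

It follows that the bounded functions $1/G$, $\kappa$ and $\partial_s\log J_{\eps_i}$ along $\sigma_i$ converge in measure to $1/J$, $\partial_r\log J$ and $\partial_s\log J$ along $\gamma$.
Also $\ddot r_i\leq C$, so the uniform convergence of $r_i$ implies $\dot r_i\to\dot r$ almost everywhere.
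We can now pass to the limit in $\dot s_i=c_i/G^2$ and in \eqref{geodesic}.

\begin{claim}\label{index}
Modulo $\ell$, the support of $\mu$ has at most $m$ points.
\end{claim}

Let $t_0\in\supp\mu$, so that $d(t_0)=0$ and $c(t_0)\neq0$.
Take any small compact interval $I\subset U\cap\{c\neq0\}$ around $t_0$, and a smooth function $\varphi$ supported in $I$ with $\varphi(t_0)\neq0$.
By \eqref{speed}, $f\geq\eps_i$ along $\sigma_i|_I$ for $i$ large.

We compute the second variation $Q_i$ of the length of $\sigma_i$ on the field $\psi=\varphi q$ times a unit normal.
The Gauss curvature is $K=-\partial_rk-k^2$, and $\dot\psi=q(\dot\varphi-k\dot r\varphi)$.
Using Lemma \ref{estimates} we get
\[
\begin{aligned}
Q_i(\psi)=\int_I(\dot\psi^2-K\psi^2)\,dt
&\leq\int_Iq^2\Big(\dot\varphi^2+2|k||\varphi\dot\varphi|+(\partial_rk+2k^2)\varphi^2\Big)dt\\
&\leq C\big(1+\mu_i(I)\big)-\frac1{\eps_i}\int_I\varphi^2\,d\mu_i,
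\end{aligned}
\]
where $C$ may depend on $\varphi$.
The first term is bounded by \eqref{force}, and $\int\varphi^2d\mu_i\to\int\varphi^2d\mu>0$.
Hence $Q_i(\psi)<0$ for $i$ large.
If the support had $m+1$ points modulo $\ell$, we would obtain $m+1$ such fields on $\sigma_i$ with disjoint supports.
This contradicts $\Index(\sigma_i)=m$ and proves the claim.

\medskip
By (a) and Claims \ref{equations} and \ref{index}, on $\real\setminus Z$ the curve $\gamma$ has unit speed and solves the geodesic equation of $g$, except at the atoms of $\mu$.
There are at most $m$ of these in a period.
At an atom $\gamma$ lies on $\partial\Sigma$, the functions $c$ and $\dot r^2$ are continuous, and $\dot r$ has a negative jump.
So $\dot r$ jumps from a positive value to its opposite, which is a reflection.

If $Z$ is empty, $\gamma$ is a periodic trajectory of length $\ell$.
Otherwise Claim \ref{ends} shows that $Z$ is finite modulo $\ell$ and cuts $\gamma$ into orthogonal arcs of total length $\ell$.
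The statement about interior points follows from (a).
\end{proof}

We can now prove the billiard conjecture.

\begin{theorem}\label{billiard theorem}
Let $(\Sigma,g)$ be a compact connected Riemannian surface with smooth boundary, for instance a smooth bounded planar domain, and let $p\in\naturals$.
There are closed billiard trajectories $\gamma_1,\ldots,\gamma_N$, with at most $p$ reflections in total, and positive integers $m_1,\ldots,m_N$ such that
\[
\width_p(\Sigma,g)=\sum_{j=1}^Nm_j\length(\gamma_j).
\]
\end{theorem}

\begin{proof}
Take $\eps_i\to0$ and apply Theorem \ref{closed case} to $M_{\eps_i}(g)$.
The resulting sums of closed geodesics have total index at most $p$.
Their lengths tend to $\width_p(\Sigma,g)$ by Lemma \ref{widths converge}.
Proposition \ref{convergence}, with $g_i=g$, gives the result.
\end{proof}

The last result of this section is the Lusternik-Schnirelmann alternative.
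It plays the role of the theorems on equal widths in \cite{marques-neves} and \cite[\S3]{aiex}.
Their proofs rely on Almgren-Pitts regularity, which on a surface only yields geodesic nets.
We pass through a perturbation of the metric instead.

\begin{theorem}\label{equal widths}
If $\width_p(\Sigma,g)=\width_{p+1}(\Sigma,g)$, then every interior point of $\Sigma$ lies on a billiard cycle of length $\width_p(\Sigma,g)$ with at most $p+1$ reflections.
\end{theorem}

\begin{proof}
Write $\width$ for the common value and fix an interior point $x$.
Choose $a$ so that the collar does not contain $x$.
Let $B_i$ be open discs, disjoint from the collar, that shrink to $x$.
Let $\beta_i\geq0$ be smooth, compactly supported in $B_i$ and equal to $1$ near $x$.

The function $\tau\mapsto\width_{p+1}(\Sigma,(1+\tau\beta_i)^2g)$ is continuous and equals $\width$ at $\tau=0$.
By Lemma \ref{ls inequality} it is larger than $\width$ for every $\tau>0$.
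So Lemma \ref{sard} provides arbitrarily small $\tau_i>0$ such that $g_i=(1+\tau_i\beta_i)^2g$ satisfies
\begin{equation}\label{new value}
\width_{p+1}(\Sigma,g_i)\notin\lengths(\Sigma,g).
\end{equation}
We take $\tau_i$ so small that $g_i\to g$ smoothly.

Fix $i$, and let $\Gamma_{i,\eps}$ be a sum of closed geodesics given by Theorem \ref{closed case} for the $(p+1)$-width of $M_\eps(g_i)$.
Then $\Gamma_{i,\eps}$ meets $B_i$ for all small $\eps$.
If not, Lemma \ref{widths converge} and Proposition \ref{convergence} give a billiard cycle of $(\Sigma,g_i)$ that avoids $B_i$ and has length $\width_{p+1}(\Sigma,g_i)$.
It is also a billiard cycle of $(\Sigma,g)$, of the same length, contrary to \eqref{new value}.

Choose $\eps_i\to0$ such that $\Gamma_{i,\eps_i}$ meets $B_i$ and has length within $1/i$ of $\width_{p+1}(\Sigma,g_i)$.
These lengths tend to $\width$.
Proposition \ref{convergence} now gives a billiard cycle of $(\Sigma,g)$ of length $\width$, with at most $p+1$ reflections, that passes through $x$.
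\end{proof}

\section{Applications}

We combine the two theorems of the previous section with the growth of the widths.
The first result needs no assumption on the surface.

\begin{theorem}\label{two orbits}
Every compact connected Riemannian surface with smooth boundary has at least two geometrically distinct periodic billiard trajectories.
If it has only finitely many, then two of them have minimal periods with irrational ratio.
\end{theorem}

\begin{proof}
It is enough to prove the second statement.
Suppose that there are finitely many geometrically distinct periodic trajectories, and that their minimal periods are pairwise commensurable.
Then these periods lie in $2\theta\integer$ for some $\theta>0$, and every closed trajectory has length in $\theta\integer$.
By Theorem \ref{billiard theorem}, $\width_p\in\theta\integer$ for all $p$.

Finitely many trajectories cannot cover the interior of $\Sigma$.
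By Theorem \ref{equal widths} the sequence $\width_p$ is therefore strictly increasing, so $\width_{p+1}\geq\width_p+\theta$ for all $p$.
This contradicts Theorem \ref{weyl}.
\end{proof}

Next we deform the boundary of a planar domain.
Fix a planar domain $\Sigma_0$, not necessarily simply connected.
Let $\mathcal{D}$ be the space of smooth embeddings $\Sigma_0\to\real^2$ with the $C^\infty$ topology, which is a Baire space.
We identify an embedding with its image, and arcs of $\partial\Sigma_0$ with their images.

\begin{theorem}\label{generic}
For every $\Omega$ in a residual subset of $\mathcal{D}$, the reflection points of the periodic billiard trajectories of $\Omega$ are dense in $\partial\Omega$.
In particular $\Omega$ has infinitely many geometrically distinct periodic billiard trajectories.
\end{theorem}

\begin{proof}
Given an open arc $I\subset\partial\Sigma_0$, let $\mathcal{U}_I$ be the interior of the set of domains that have a periodic trajectory with a reflection point in $I$.
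By Baire's theorem, applied to a countable basis of arcs, it suffices to show that $\mathcal{U}_I$ is dense.

Fix $\Omega\in\mathcal{D}$ and an open neighbourhood $\mathcal{O}$ of it.
Let $\nu$ be the outer unit normal of $\partial\Omega$.
For small $u\in C^\infty(\partial\Omega)$, let $\Omega_u$ be the domain bounded by $x\mapsto x+u(x)\nu(x)$.
It is an element of $\mathcal{D}$ once $u\nu$ is extended to $\Omega$ by a fixed cut-off.

Choose $\beta\geq0$ on $\partial\Omega$, non-zero and supported in $I$, such that $\Omega_{t\beta}\in\mathcal{O}$ for $t\in[0,1]$.
Since $\area(\Omega_\beta)>\area(\Omega)$, Theorem \ref{weyl} gives $p$ with $\width_p(\Omega_\beta)>\width_p(\Omega)$.

Let $V$ be the space of functions that are trigonometric polynomials of degree at most $p+2$ on each component of $\partial\Omega$.
By Hermite interpolation, the values and first derivatives of an element of $V$ can be prescribed at any $p+2$ distinct points.
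Let $W\subset V$ be an open ball around $0$, so small that
\begin{equation}\label{jump}
\Omega_{u+t\beta}\in\mathcal{O},\qquad\width_p(\Omega_{u+\beta})>\width_p(\Omega_u)\qquad\text{for all }u\in W,\ t\in[0,1].
\end{equation}
Call $(u,t)\in W\times(0,1)$ \emph{bad} if $\Omega_{u+t\beta}$ has a periodic trajectory with at most $p+2$ distinct reflection points, three of which are collinear.

\begin{claim}\label{bad}
The bad pairs form a set of measure zero.
\end{claim}

Let $3\leq n\leq p+2$.
Given distinct points $x_1,\ldots,x_n\in\partial\Omega$, let $y_j$ be the corresponding points of $\partial\Omega_{u+t\beta}$, and $T_j$ the tangent directions there.
By the choice of $V$, the map
\[
(x_1,\ldots,x_n,u,t)\mapsto(y_j,T_j)_{j=1}^n\in(\real^2\times\real P^1)^n
\]
is a submersion.

Suppose that the $y_j$ are the distinct reflection points of a periodic trajectory, numbered so that $y_1,y_2,y_3$ are collinear.
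For each $j$ choose one reflection at $y_j$, and let $y_{j^-}$ and $y_{j^+}$ be the preceding and following reflection points.
Then $T_j$ is orthogonal to the non-zero vector
\[
N_j=\frac{y_{j^-}-y_j}{|y_{j^-}-y_j|}+\frac{y_{j^+}-y_j}{|y_{j^+}-y_j|}.
\]
Fix the indices $j^\pm$.
Consider the configurations in which the $y_j$ are distinct, $y_1,y_2,y_3$ are collinear, and $N_j\neq0$ and $T_j\perp N_j$ for all $j$.
They form a submanifold of codimension $n+1$.
Its preimage has dimension $\dim V$, so it projects to a null set of $W\times(0,1)$.
There are finitely many choices of $n$ and $j^\pm$, and the claim follows.

\begin{claim}\label{orbit}
Some $\Omega'\in\mathcal{O}$ has a periodic trajectory $\gamma$ with a reflection point in $I$ and with no three distinct reflection points collinear.
\end{claim}

By Claim \ref{bad} and Fubini's theorem we can fix $u\in W$ such that $(u,t)$ is bad only for a null set of $t$.
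The function $t\mapsto\width_p(\Omega_{u+t\beta})$ is Lipschitz, so it maps this set to a null set.
By \eqref{jump} its image contains an interval.
Lemma \ref{sard} then gives $t\in(0,1)$ such that $(u,t)$ is not bad and $\Omega'=\Omega_{u+t\beta}$ satisfies $\width_p(\Omega')\notin\lengths(\Omega_u)$.

Take a billiard cycle of $\Omega'$ of length $\width_p(\Omega')$, as in Theorem \ref{billiard theorem}.
It is not a formal cycle of $\Omega_u$, so one of its trajectories has a reflection or an end in $I$.
If this trajectory is an orthogonal arc, we run it forth and back.
We obtain a periodic trajectory with at most $p+2$ distinct reflection points, one of them in $I$.
As $(u,t)$ is not bad, the claim is proved.

\medskip
It remains to make $\gamma$ survive perturbations.
Choose a smooth $\varphi\geq0$ on $\partial\Omega'$ that vanishes exactly at the reflection points of $\gamma$, with $\varphi''>0$ there.
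For small $\tau>0$ the domain $\Omega'_{\tau\varphi}$ lies in $\mathcal{O}$, contains $\Omega'$, and still has $\gamma$ as a periodic trajectory.
By Claim \ref{orbit}, no reflection point lies in the interior of a segment of $\gamma$.
So the segments meet $\partial\Omega'_{\tau\varphi}$ only at their ends, and there transversally.

Let $z_1,\ldots,z_n$ be the successive reflection points of $\gamma$, now listed with repetitions.
Let $\alpha_j\in(0,\pi/2]$ be the angle between $\gamma$ and the boundary at the $j$-th reflection.
The length of $n$-gons inscribed in $\partial\Omega'_{\tau\varphi}$ is a function on $(\partial\Omega')^n$, and $(z_1,\ldots,z_n)$ is a critical point of it.
Its Hessian there is $H+\tau\Delta$, where $H$ does not depend on $\tau$ and $\Delta$ is diagonal with entries $2\varphi''(z_j)\sin\alpha_j>0$.
So the Hessian is invertible for all but finitely many $\tau$.

For such a $\tau$, the implicit function theorem gives a critical polygon close to $\gamma$ in every domain close to $\Omega'_{\tau\varphi}$.
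This polygon stays inside the domain, because the segments of $\gamma$ meet the boundary only at their ends and transversally.
It is therefore a periodic trajectory with a reflection point in $I$.
Hence $\Omega'_{\tau\varphi}\in\mathcal{U}_I\cap\mathcal{O}$.
\end{proof}

We end with a consequence for the \emph{length spectrum}, that is, the set of lengths of all periodic billiard trajectories, iterates included.

\begin{corollary}
Let $\{\Omega_t\}_{t\in[0,1]}$ be a continuous path in $\mathcal{D}$.
If the length spectrum of $\Omega_t$ does not depend on $t$, then neither does the area of $\Omega_t$.
\end{corollary}

\begin{proof}
By Theorem \ref{billiard theorem}, $2\width_p(\Omega_t)$ is a finite sum of elements of the length spectrum, so it lies in $\lengths(\Omega_0)$.
This set has measure zero and $\width_p(\Omega_t)$ is continuous in $t$.
Thus every width is constant along the path, and so is the area by Theorem \ref{weyl}.
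\end{proof}

\end{document}
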